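\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.4in]{geometry}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\D}{\check{D}}
\newcommand{\CC}{\mathscr{C}}
\newcommand{\Sb}{\overline{\mathcal{S}}}

\title{Frobenius Multiplicities and Atypicality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

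\begin{abstract}
Urbanik bounded the heights of the fibres with a CM summand in a degenerating one-parameter family, and deduced their finiteness in weight one. We prove finiteness theorems in arbitrary weight, with no degeneration hypothesis. Over any number field, $\Q$ included, all but a doubly exponentially small proportion of the pencils of hypersurfaces of large degree have only finitely many complex members with an exceptional algebraic cycle on some self-product. For surfaces this proves de Jong's conjecture for those pencils.

For every one-parameter family with full symplectic or orthogonal monodromy, we show that atypical points have bounded local degree at almost every prime, and that only finitely many fibres have a CM summand whose field splits at such a prime.
\end{abstract}

\tableofcontents

\section{Introduction}

Fix $n\ge 2$ and a number field $K\subset\C$. Two forms $P_0,P_1$ of degree $\delta$ in $n+2$ variables over $\mathcal{O}_K$ span a pencil of hypersurfaces $X_u=\{P_0+uP_1=0\}\subset\PP^{n+1}$. Call a smooth complex member \emph{exceptional} if one of its self-products carries an algebraic cycle whose class has infinite monodromy orbit. This happens if the primitive cohomology of $X_u$ has a summand with complex multiplication by algebraic correspondences, and also if $n=2$ and $X_u$ has Picard number at least two. We measure sets of pairs $(P_0,P_1)$ by their density in the lattice of coefficients, using dilates of a box.

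\begin{thm}\label{pencilthm}
There is $\gamma=\gamma(n)>0$ such that, for $\delta$ large in terms of $n$ and $K$, the pairs $(P_0,P_1)$ whose pencil has infinitely many exceptional members have upper density at most $\exp(-e^{\gamma\delta})$.
\end{thm}

Nothing is assumed about the degree, reduction or ramification of the members, and one may take $K=\Q$. Proposition \ref{pencilcrit} gives explicit sufficient conditions on a single pencil. For $n=2$ the theorem confirms, for all the remaining pencils, de Jong's conjecture that a Lefschetz pencil of surfaces of degree at least five has only finitely many members of Picard number greater than one (see \cite[\S3]{BKU2}).

Our starting point is the work of Urbanik \cite{U}. He considers a family over a curve with a normal crossing degeneration having two independent vanishing cycles, and bounds the height of a point with a CM summand by a power of its degree \cite[Thm.~1.5]{U}. Hypersurfaces degenerating to hyperplanes are an example \cite[Cor.~1.8]{U}. He obtains finiteness only for curves and abelian varieties \cite[Thms.~1.1, 1.3]{U}. Our method gives finiteness statements in any weight, in the following setting.

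\begin{defn}\label{maindef}
Let $\pi:X\to S$ be smooth and projective over a smooth geometrically connected $K$-curve. Let $\V\subset R^w\pi_*\Q$ be the primitive part, with rank $m$ and polarization $Q$. It has \emph{large monodromy} if its connected algebraic monodromy group $G$ is $\mathrm{Sp}_m$ with $m\ge4$, or $\mathrm{SO}_m$ with $m\ge5$.

An \emph{algebraic tensor} at $s\in S(\C)$ is an element of some $\V_s^{\otimes a}$ which is a component, for the K\"unneth and Lefschetz decompositions, of the class of an algebraic cycle on $X_s^a$. Let $H_s\subset\mathrm{Aut}(\V_s,Q)$ be the group fixing all algebraic tensors, and let $\h_s\subset\g$ be the Lie algebras of $H_s$ and $G$. The point $s$ is \emph{exceptional} if $\h_s\ne\g$. It is \emph{atypical} if
\[ c(s):=\dim \g_\C/(\h_{s,\C}+F^0\g_\C)\ \ge\ 2 . \]
A \emph{CM summand with field $E$} is a Hodge summand $W\subset\V_s$ whose Hodge endomorphisms are algebraic tensors and form a CM field $E$ of degree $\dim W$.
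\end{defn}

\begin{thm}\label{cmthm}
Suppose $\V$ has large monodromy. For all but finitely many primes $p$, only finitely many $s\in S(\C)$ have a CM summand whose field is completely split at $p$. In particular, each CM field occurs at only finitely many points.
\end{thm}

Both theorems rest on a bound for local degrees, which takes the place of the height bound of \cite{U}.

\begin{thm}\label{localthm}
Suppose $\V$ has large monodromy. There is a constant $B$ such that, for all but finitely many primes $\p$ of $K$, all but finitely many atypical points $s$ satisfy $[K(s)_v:K_\p]\le B$ for every $v\mid\p$.
\end{thm}

Theorem \ref{pencilthm} comes from the following criterion. Ordinary primes, and the model $\Sb$ of the completed curve, are defined in \S\ref{prelimsec}. The integer $b$ is defined in \S\ref{corrsec}; it equals $1$ when $\V$ has no non-trivial self-correspondence.

\begin{thm}\label{critthm}
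There are absolute constants $\varepsilon>0$ and $k_0$ with the following property. Suppose $\V$ has large monodromy and no Hodge number exceeds $0.7\,m$. Let $\p$ be an ordinary prime with residue field $\F_q$. Suppose that, for each $f<k_0b$ and each point of $\Sb(\F_{q^f})$, every eigenvalue of the $q^f$-Frobenius has multiplicity less than $\varepsilon m$. Then $S(\C)$ contains only finitely many exceptional points.
\end{thm}

\begin{rem}
The Zilber-Pink conjecture predicts finitely many atypical points for every family with large monodromy. We do not prove this. In a residue disc where Frobenius has very large multiplicities, the $p$-adic equations we use can have infinitely many solutions, and we cannot show that every family has a prime without such discs. We also do not recover the height bound of \cite{U}, which covers all CM fields at once and needs only that $\V$ be absolutely simple.
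\end{rem}

\subsection{Strategy and Previous Work}

To pass from a height bound to finiteness by the Pila-Zannier strategy one needs the Masser-W\"ustholz estimates, which have no known analogue in higher weight. We work instead at one prime. An exceptional point gives a horizontal Frobenius-invariant tensor on its residue disc, and the proof has three steps.
\begin{itemize}
\item[(1)] Galois conjugates of the point which are close to one another, or close to its Frobenius iterates, impose conditions on the \emph{same} horizontal tensor. For an atypical point, the Ax-Schanuel theorem bounds the number of such conjugates (\S\ref{funcsec}).
\item[(2)] A highly ramified point does have many close conjugates. Otherwise its tensor would approximate a bounded solution on Dwork's generic disc, which a theorem of Tsuzuki forbids. With (1) this bounds the ramification, and then the residue degree (\S\ref{localsec}).
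\item[(3)] The points now lie in finitely many closed discs. In each disc, Frobenius confines them to a proper analytic subset (\S\ref{discsec}).
\end{itemize}

Treating ramification first and Frobenius afterwards follows the work of Coleman \cite{Col} and Buium \cite{Bui} on torsion points. It has been developed for Zilber-Pink in abelian varieties by Dogra and Pandit \cite{DP}, and by Dogra and Saha \cite{DS}. The dimension counts in (1) are of the kind used for geometric Zilber-Pink \cite{BKU1}. The comparison in (3) between a Frobenius centralizer and a period image is the idea of Lawrence and Venkatesh \cite{LV}. For hypersurfaces we bound multiplicities by the positivity argument of Drinfeld and Vl\u{a}du\c{t} \cite{DV}.

\subsection{Additional Related Work}

In Shimura varieties the $G$-function method has been extended by Daw and Orr \cite{DO}. Recent preprints remove the degeneration hypothesis for curves in $\mathcal{A}_2$ \cite{OAI} and in $Y(1)^3$ \cite{Pap}. These do not concern the variations of Theorem \ref{pencilthm}. For general families, Cadoret and Tamagawa \cite{CT} give finiteness of the exceptional points of \emph{bounded degree}. Maulik and Poonen \cite{MP} show that the locus where the Picard number jumps is nowhere $p$-adically dense, and Baldi, Binyamini and Urbanik \cite{BBU} prove the density of algebraic Hodge generic points. The results of \cite{BKU1,BKU2} concern Hodge loci of positive dimension.

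\subsection{Notational Conventions}

We keep Definition \ref{maindef} and assume large monodromy, so $\g$ is absolutely simple.
\begin{itemize}
\item[-] $(\HH,\nabla,F^\bullet,Q)$ is the de Rham realization of $\V$.
\item[-] In any realization, $\g$ denotes the $Q$-skew endomorphisms, and $T$ the endomorphisms of $\g$ of trace zero. By Schur's lemma $T$ has no $G$-invariants.
\item[-] $\D$ is the variety of self-dual flags of the same type as $F^\bullet$. A \emph{grading} of such a flag is an element $\mu\in F^0\g$ acting on $\mathrm{gr}^j_F$ by $j-w/2$.
\item[-] Given $\p$, we fix an isomorphism $\C\cong\C_p$ inducing it.
\end{itemize}
Since $\V$ is absolutely simple with infinite monodromy, Griffiths transversality shows that its non-zero Hodge numbers are consecutive, and there are at least two of them. For even $w$ the middle one is therefore non-zero. Hence $\D$ is a single $G$-orbit, of dimension at least two. Because $G$ is the connected monodromy group, \emph{every germ of the period map has Zariski dense image in $\D$}.

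\section{Cohomological Preliminaries}\label{prelimsec}

\subsection{Envelopes}\label{envsec}

The exceptional points form a countable set stable under $\mathrm{Aut}(\C/K)$, so they are algebraic. Let $s$ be one. Algebraic tensors are Hodge classes. Hence $\h_{s,\C}$ contains a grading of $F^\bullet_s$, and the Weil operator induces a Cartan involution of $H_s$, which is thus reductive. We enlarge $\h_s$ in one of two ways.
\begin{itemize}
\item[-] Let $L\subset G$ be the centralizer of the connected centre of $H_s^\circ$. The \emph{basic envelope} of $s$ is the Lie algebra of $H_s^\circ Z(L)^\circ$.
\item[-] Suppose $\V_{s,\C}$ has an irreducible $H_s^\circ$-submodule of dimension $m-a$ with $0<a<m/2$. It is unique, hence defined over $\Q$, and it is too large to be isotropic, hence non-degenerate. Its stabilizer in $\g$ is the \emph{split envelope} of $s$.
\end{itemize}
An envelope $\h$ is reductive, with $0\ne\h\ne\g$. Its \emph{type} is the pair $(\CC,c)$, where $\CC$ is the conjugacy class of $\h_\C$ under the isometry group, viewed in a Grassmannian, and $c=\dim\g_\C/(\h_\C+F^0\g_\C)$. Given a type, put
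\[ I=\{(\h,F)\in\CC\times\D:\ \h\text{ contains a grading of }F,\ \dim\g/(\h+F^0\g)=c\}. \]
Both $\CC$ and $I$ are invariant under similitudes, so they make sense in any fibre of $\HH$.

\begin{lem}\label{typelem}
Only finitely many types occur, and the basic envelope has $c=c(s)$. The set $I$ is locally closed, and its fibres over $\CC$ have codimension $c$ in $\D$.
\end{lem}

\begin{proof}
There are finitely many conjugacy classes of Levi subgroups $L$, and of connected semisimple subgroups of each $L$ \cite{Ric}. These determine the basic envelope, and $a$ determines the class of the split one. The group $Z(L)$ commutes with the grading in $\h_{s,\C}$, so its Lie algebra lies in $F^0\g$. Thus $c=c(s)$. Finally, the gradings lying in a given $\h$ are semisimple with prescribed eigenvalues, so they form finitely many classes under the connected group of $\h$. Each class gives a closed orbit in $\D$, and the fibre of $I$ is the union of those of codimension $c$.
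\end{proof}

To an envelope we attach $\lambda\in T_s$, the trace-free part of the orthogonal projector of $\g$ onto $\h$. It is non-zero and determines $\h$. It commutes with a grading, so it lies in $F^0T_s$.

The comparison isomorphisms respect cycle classes, and our constructions commute with extension of scalars. So $\h$ and $\lambda$ have de Rham and $p$-adic \'etale realizations, which correspond under comparison. The group $\mathrm{Gal}(\overline{\Q}/K(s))$ permutes the algebraic tensors, and therefore fixes $\lambda$.

\subsection{Good Primes}\label{goodsec}

\begin{defn}
An odd unramified prime $\p$ is \emph{good} if the following holds. The curve $S$ is the generic fibre of $\Sb\setminus\mathcal{D}$, for a smooth projective curve $\Sb$ and an \'etale divisor $\mathcal{D}$ over $\mathcal{O}_{K_\p}$. The map $\pi$ extends to a projective morphism to $\Sb$ which is smooth away from $\mathcal{D}$ and semistable along $\mathcal{D}$.
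\end{defn}

In proving Theorems \ref{cmthm} and \ref{localthm} we may enlarge $K$, remove finitely many points from $S$, and pass to a finite cover. By semistable reduction \cite{KKMS} and spreading out, we may then assume that almost all primes are good.

Let $\p$ be good with residue field $\F_q$, and let $\breve K$ be the completed maximal unramified extension of $K_\p$. The bundle $\HH$, with $F^\bullet$ and $Q$, extends over the boundary with nilpotent residues. A \emph{chart} is the affinoid $Y$ attached to an affine open of $\Sb$ which has an \'etale coordinate $x$ with zero scheme $\mathcal{D}$, and on which $F^0T$ and $T/F^0T$ are free. Finitely many charts cover the curve. Let $\Phi:Y\to Y$ be the $K_\p$-linear lift of the $q$-Frobenius with $\Phi^*x=x^q$.

Log crystalline cohomology \cite{HK} gives a horizontal similitude $A:\Phi^*\HH\to\HH$. Parallel transport between two points $y,y'$ of one residue disc converges, and is analytic in the pair, when $|x(y')-x(y)|<|x(y)|$.

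On the residue disc of $\bar s\in\Sb(\F_{q^f})$ we use the coordinate $t=x-[x(\bar s)]$, where the brackets denote the Teichm\"uller lift. A \emph{closed subdisc} is given by $|t|\le\rho$ with $\rho<1$. Let $M(\bar s)$ be the fibre of $\HH$ at $t=0$. Dwork's trick gives an isometry on the whole disc,
\begin{equation}\label{dwork}
\HH\cong M(\bar s)\otimes\mathcal{O},\qquad \nabla=d+N\,dt/t ,
\end{equation}
where $N=0$ unless $\bar s\in\mathcal{D}$. The space $M(\bar s)$ is the primitive log crystalline cohomology of the fibre over $\bar s$. The $f$-th iterate of $A$ induces on it the linear $q^f$-Frobenius $\varphi_f$ of Theorem \ref{critthm}.

We use the comparison theorem in the following form.

\begin{thm}\label{compthm}
Let $L/K_\p$ be finite of residue degree $f$, and let $s\in S(L)$ reduce to $\bar s$. The Galois representation $\V_s\otimes\Q_p$ is semistable. Its Fontaine module is $M(\bar s)$, with monodromy operator a non-zero multiple of $N$. On the kernel of $N$ in any tensor construction, the identification $M(\bar s)\otimes L\cong\HH_s$ is the value of \eqref{dwork} at $s$.
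\end{thm}

The first two assertions are \cite{Tsuji} and, for local equations $z_1\cdots z_r=x(s)$, \cite[Thm.~9.5]{CK}. The last is the construction of the isomorphisms of Berthelot-Ogus \cite[\S2]{BO} and Hyodo-Kato \cite[\S5]{HK}: a class is extended Frobenius-equivariantly over a disc, and then evaluated.

An element of $\mathrm{Gal}(\overline{K}_\p/K_\p)$ has \emph{degree} $a\ge0$ if it acts on the residue field by the $q^a$-th power.

\begin{cor}\label{flatcor}
Let $\h$ be an envelope of $s$. Then $\lambda$ is the value at $s$ of a horizontal section $\Lambda$ of $T$ on the whole residue disc of $s$, defined over $\breve K$. If $\sigma$ has degree $a$, the $a$-th iterate of $A$ carries $(\Phi^a)^*(\sigma\Lambda)$ to $\Lambda$. If $K_\p(s)$ has residue degree $f$, the subalgebra corresponding to $\h$ under \eqref{dwork} is stable under $N$ and $\varphi_f$.
\end{cor}

\begin{proof}
Being Galois invariant, $\lambda$ lies in the Fontaine module of $T_s$, where it is fixed by Frobenius and killed by $N$. Apply Theorem \ref{compthm}.
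\end{proof}

\subsection{Ordinary Primes}

A good prime is \emph{ordinary} if the primitive cohomology of some smooth geometric fibre of the reduction has equal Newton and Hodge polygons. The same then holds at the generic point of the reduction.

\begin{lem}\label{ordlem}
All but finitely many good primes are ordinary.
\end{lem}

\begin{proof}
For almost all $\p$, the reduction of $\HH$ carries the conjugate filtration. This is a horizontal self-dual flag of the same type as $F^\bullet$, and a fibre is ordinary exactly when the two flags are opposite \cite[\S1.3]{DeOrd}. Let $\Theta\subset\D\times\D$ be the divisor of non-opposite pairs.

Enlarging $K$, expand the period map at a $K$-point as $F(z)\in\D(K[[z]])$. The flags $F'$ for which $(F',F(z))$ lies in $\Theta$ modulo $z^J$ form a closed subset of $\D$. These subsets decrease with $J$, and have empty intersection because $F(z)$ is Zariski dense. So one of them is empty, and it stays empty modulo almost all $\p$. For $p>J$ the conjugate filtration is constant modulo $z^J$ in the horizontal frame. It is therefore generically opposite to $F^\bullet$.
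\end{proof}

\section{Functional Relations between Conjugates}\label{funcsec}

We need the following case of the Ax-Schanuel theorem \cite[Thm.~A]{BCFN}.

\begin{thm}\label{asthm}
Let $Z$ be a smooth irreducible complex variety with a regular singular flat bundle whose connected algebraic monodromy group $G_Z$ is semisimple. Let $y(z)$ be a non-constant Zariski dense formal arc in $Z$, and $g(z)$ a horizontal frame along it. Then the Zariski closure of $(y(z),g(z))$ in the frame bundle has dimension greater than $\dim G_Z$.
\end{thm}

The cited theorem concerns analytic subvarieties of a horizontal leaf. One applies it to a component, containing the arc, of the intersection of the leaf with the Zariski closure.

\subsection{Correspondences}\label{corrsec}

A \emph{correspondence} is an irreducible closed curve in $(S\times S)_\C$, dominating both factors, on whose normalization the monodromy of $\mathrm{pr}_1^*\V\oplus\mathrm{pr}_2^*\V$ has dimension less than $2\dim G$. The diagonal is an example. Two points are \emph{related} if their pair lies on a correspondence.

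By Goursat's lemma, the two local systems of $\Q$-Lie algebras $\g$ become isomorphic on a finite cover of a correspondence. The isomorphism spans the space of invariant homomorphisms, so by the theorem of the fixed part it respects Hodge structures.

\begin{lem}\label{corrlem}
There are finitely many correspondences. If $S$ moves in an algebraic family of curves with large monodromy in the base of a fixed smooth projective family, the related pairs form a constructible set.
\end{lem}

\begin{proof}
Consider the bundle over $S\times S$ of Lie algebra isomorphisms $\alpha:\g_y\to\g_{y'}$, foliated by its horizontal leaves. Let $P$ be the closed subvariety where $\alpha$ respects $F^\bullet$. Let $R\subset P$ be the set of points at which the leaf meets $P$ in a germ of positive dimension. A germ has positive dimension exactly when, for every $j$, its local ring modulo the $j$-th power of the maximal ideal has length at least $j$. These are rank conditions on matrices of regular functions. So $R$ is Zariski closed, also in families. Every correspondence lies in the image of $R$.

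Suppose this image is dense. Choose a general point $y$ and a small disc of points $y'$ such that all $(y,y')$ lie in the image. We may assume that the period map embeds a neighbourhood of $y$, and the disc, as curves $\Gamma,\Gamma'\subset\D$. Here we regard $\D$ as a variety of filtrations on $\g$. For each $y'$, some $\alpha$ carries the germ $(\Gamma,F_y)$ onto $(\Gamma',F_{y'})$. These $\alpha$ form an uncountable analytic set, which must contain a curve. Differentiating along it gives a non-zero element of $\g$ whose vector field is tangent to $\Gamma'$. By analytic continuation the space of such elements is stable under monodromy, so it is all of $\g$. This contradicts $\dim\D\ge2$.

The image of $R$ thus has dimension at most one. Through each of its points passes an analytic curve, inside the image, along which the two period maps agree up to a constant $\alpha$. The closure of that curve dominates both factors, as the period map is non-constant. It is a correspondence, as its period image is not dense in $\D\times\D$. So the image of $R$ is the union of the correspondences.
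\end{proof}

Let $b$ be the largest number of points related to one point, that point included. Choosing greedily, we see that \emph{any $kb$ distinct points include $k$ which are pairwise unrelated}.

\subsection{Conjugates near a Graph of Frobenius}

\begin{prop}\label{nearprop}
Fix a good prime, a chart $Y$, a type $(\CC,c)$, and an integer $k$ with $k(c-1)\ge\dim\CC$. Fix also integers $a_1,\dots,a_k\ge0$ and a real number $r<1$. Only finitely many $s\in Y$ with an envelope of this type admit Galois elements $\sigma_i$ of degree $a_i$ such that the points $\sigma_is$ are pairwise unrelated and
\[ |x(\sigma_is)-x(s)^{q^{a_i}}|\le r\qquad(1\le i\le k). \]
\end{prop}

\begin{proof}
Suppose there are infinitely many such $s$, and choose the $\sigma_i$ for each. We may assume $r\in p^{\Q}$. Take $r'<1$ in $p^\Q$ with $(r')^{q^{a_i}}>r$ for all $i$.

Assume first that $|x(s)|\ge r'$ for infinitely many $s$. Let $Z$ be the affinoid of tuples $(y,y_1,\dots,y_k)$ such that $|x(y)|\ge r'$, the point $y_i$ lies in the residue disc of $\Phi^{a_i}(y)$, and $|x(y_i)-x(y)^{q^{a_i}}|\le r$. Transport from $y_i$ to $\Phi^{a_i}(y)$, followed by the iterate of $A$, gives horizontal similitudes $\theta_i:\HH_{y_i}\to\HH_y$ which are analytic on $Z$. Let $\widetilde Z\to Z$ be the Grassmann bundle of $\g_y$. Each $s$ gives a point $(s,\sigma_1s,\dots,\sigma_ks,\h)$ of $\widetilde Z$. By Corollary \ref{flatcor}, $\theta_i$ carries $\sigma_i\h$ to $\h$. So this point satisfies
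\begin{equation}\label{incid}
(\h,\theta_iF_{y_i})\in I\qquad(1\le i\le k).
\end{equation}

Otherwise, since $|x|=1$ on the discs away from $\mathcal{D}$, infinitely many $s$ lie in the subdisc $|x|\le r'$ at a single $\bar s\in\mathcal{D}$. In this case let $Z$ be the product of the $k$ subdiscs $|x|\le r'$ containing the $\sigma_is$. Let $\theta_i:\HH_{y_i}\to M(\bar s)$ be \eqref{dwork} followed by the iterate of Frobenius. Let $\widetilde Z$ be the product of $Z$ with the projective variety of $N$-stable subspaces of $\g$. By Corollary \ref{flatcor}, each $s$ again gives a point satisfying \eqref{incid}. Away from the centres, the $\theta_i$ are locally horizontal up to factors in $\exp(\C_pN)$. These factors preserve $N$-stable subspaces, so they do not affect \eqref{incid}.

In both cases $\widetilde Z$ is projective over an affinoid, so its Zariski topology is Noetherian. Hence infinitely many of our points form a dense subset of an irreducible closed subspace. No $y_i$ is constant on it, because Galois orbits are finite. One of our points is therefore a smooth point of the subspace at which every $dy_i$ is non-zero. Take a formal arc in the subspace, through this point, along which no $y_i$ is constant. As $I$ is locally closed, \eqref{incid} holds along the arc.

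After rescaling by constants, we obtain arcs $y_i(z)$ in $S$, horizontal isometric frames $g_i(z)$ along them, and an arc $\h(z)$ in $\CC$, with $(\h,g_i^{-1}F_{y_i})\in I$ for all $i$. By Lemma \ref{typelem}, the tuples $(y_i,g_i)_i$ for which such an $\h$ exists form a constructible set of dimension at most
\[ \dim\CC+k(1+\dim G-c)\le k\dim G. \]
Apply Theorem \ref{asthm} to a resolution of the Zariski closure of $(y_i(z))_i$ in $S^k$. Its monodromy group is smaller than $G^k$. A subalgebra of $\g^k$ surjecting onto every pair of factors is all of $\g^k$, so the projection to some pair $(i,j)$ is smaller than $G\times G$. The closure of $(y_i(z),y_j(z))$ is then a correspondence. Setting $z=0$ shows that $\sigma_is$ and $\sigma_js$ are related, a contradiction.
\end{proof}

\section{Bounding Local Degrees}\label{localsec}

Fix an ordinary prime and a chart $Y$. Give $T$ the sup norm of a basis over $Y$ adapted to $F^0T$. The horizontal section with value $v$ at $y$ is
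\[ \sum_{j\ge0}G_j(y)\,v\,(x-x(y))^j , \]
where $G_0=1$ and $x^jG_j$ is a matrix of functions on $Y$.

\subsection{Growth of Horizontal Sections}

Let $\mathcal{E}$ be the completion of the function field of $Y$ for the Gauss norm. Call $v\in T_{\mathcal{E}}$ \emph{bounded} if $\sup_j|G_jv|<\infty$, that is, if it gives a bounded horizontal section on Dwork's generic disc. The same definition applies to any $F$-isocrystal. The bounded vectors form a Frobenius-stable subspace containing the part of minimal slope. Tsuzuki proves that an irreducible overconvergent $F$-isocrystal on a curve is ``pure of bounded quotient'' \cite[Thm.~3.27 and its corollary]{Tsz}. Applied to the dual, this reads as follows.

\begin{thm}[Tsuzuki]\label{tszthm}
For an irreducible overconvergent $F$-isocrystal on a smooth connected curve over $\F_q$, the bounded vectors at the generic point are exactly those in the part of minimal slope.
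\end{thm}

\begin{lem}\label{unbddlem}
No non-zero vector of $F^0T_{\mathcal{E}}$ is bounded.
\end{lem}

\begin{proof}
Take a composition series of $T$ as an overconvergent $F$-isocrystal. By \eqref{dwork} its terms extend across the boundary discs, so by GAGA they are algebraic subconnections. They are therefore stable under $\g$. Each graded piece is a representation of $\g$ without invariants, hence faithful.

After passing to a perfect residue field, the slope decomposition of $\HH_{\mathcal{E}}$ defines a non-zero semisimple element of $\g$, acting on the part of slope $\alpha$ by $\alpha-w/2$. Its eigenvalues on a graded piece are the slopes of that piece. They sum to zero and do not all vanish, so the minimal one is negative. By Theorem \ref{tszthm}, the space of bounded vectors of $T_{\mathcal{E}}$ has only negative slopes.

The fibre of $T$ at the Teichm\"uller lift of the generic point is weakly admissible, by the crystalline comparison theorem. Its Newton and Hodge polygons agree, because $\p$ is ordinary. If its part of negative slope has rank $h$, weak admissibility forces the Hodge indices of that part to be the $h$ smallest ones of $T$. These are negative, so that part meets $F^0$ trivially.
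\end{proof}

\begin{lem}\label{growthlem}
For each $B_0>0$ there are $J$ and $r_1<1$ such that
\[ \max_{j\le J}|G_j(y)v|\ge B_0|v| \]
for all $y\in Y(\C_p)$ with $|t(y)|>r_1$ and all $v\in F^0T_y$.
\end{lem}

\begin{proof}
The lattices $L_J=\{v\in F^0T_{\mathcal{E}}:|G_jv|\le1\text{ for }j\le J\}$ decrease, and have zero intersection by Lemma \ref{unbddlem}. As $\mathcal{E}$ is complete and discretely valued, Chevalley's lemma shows that $L_J\subset p^aL_0$ for any given $a$ and large $J$. Take $p^a\ge2B_0$.

The rows of $G_0,\dots,G_J$, restricted to $F^0T$, generate the dual of $L_J$. Choose a basis among them. The inverse of the resulting square matrix has entries which are meromorphic on $Y$, of Gauss norm at most $1/(2B_0)$. A meromorphic function has absolute value equal to its Gauss norm on all but finitely many residue discs. On the others, its absolute value tends to the Gauss norm as $|t|\to1$. So these entries are bounded by $1/B_0$ wherever $|t|$ is close enough to $1$.
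\end{proof}

\subsection{Clusters of Conjugates}

\begin{prop}\label{clusterprop}
For each $\kappa\ge1$ there is $r<1$ with the following property. Let $s\in Y$ be exceptional, and let $e$ be the ramification index of $K_\p(s)/K_\p$. Then the closed disc $D(s,r)$ contains at least $\min(e,\kappa)$ conjugates of $s$ under inertia.
\end{prop}

\begin{proof}
Choose $C>0$ such that $A$ has norm at most $p^{C/2}$ on $T$ over $Y$. Choose $r_0<1$ such that $|G_j(y)|r_0^j\le1$ for all $j$ whenever $|x(y)|\ge1/p$. This is possible because $|j!\,G_j|$ and $|1/j!|$ grow at most exponentially there. Put $B_1=r_0^{-C\kappa}$, and apply Lemma \ref{growthlem} with $B_0=4B_1$. Take $r<1$ in $p^\Q$ with $r\ge\max(r_0,r_1,1/p)$ and $r^J\ge1/2$.

The point $s$ has $e$ conjugates under inertia. They all lie on the circle $|t|=\rho$, where $\rho=|t(s)|\le p^{-1/e}$. If $\rho\le r$ we are done. So suppose $\rho>r$, and that $D(s,r)$ contains fewer than $\kappa$ of them.

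Let $\Lambda$ be the section of Corollary \ref{flatcor} for the basic envelope. Write $|\cdot|_\rho$ for the sup norm on $|t|\le\rho$. Since $\rho\ge1/p$, the map $\Phi$ sends the subdisc of radius $\rho^{1/q}$ into a subdisc of radius $\rho$. For $\sigma$ of degree one we have $\Lambda=A\,\Phi^*(\sigma\Lambda)$ and $|\sigma\Lambda|_\rho=|\Lambda|_\rho$. Hence
\begin{equation}\label{doubling}
|\Lambda|_{\rho^{1/q}}\le p^{C/2}|\Lambda|_\rho .
\end{equation}
The residue field of $\breve K$ is infinite. So some combination $g$ of the coordinates of $\Lambda$, with integral coefficients in $\breve K$, has the same sup norm as $\Lambda$ both on $|t|\le\rho$ and on $D(s,r)$. If $g$ has $\nu$ zeros in $|t|\le\rho$, counted with multiplicity, then \eqref{doubling} gives $(\rho^{1/q}/\rho)^\nu\le p^{C/2}$. As $\rho\le p^{-1/e}$, we get $\nu\le Ce$.

The conjugates of $D(s,r)$ are more than $e/\kappa$ disjoint discs inside $|t|\le\rho$. Each contains the same number of zeros of $g$, since $g$ is defined over $\breve K$. So $g$ has at most $C\kappa$ zeros in $D(s,r)$, and
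\[ \sup_{D(s,r)}|\Lambda|=\sup_{D(s,r)}|g|\le (r/r_0)^{C\kappa}\sup_{D(s,r_0)}|g|\le B_1|\lambda| . \]
But $0\ne\lambda\in F^0T_s$, so by Lemma \ref{growthlem} the left side is at least $r^JB_0|\lambda|\ge2B_1|\lambda|$. This is a contradiction.
\end{proof}

\subsection{Proof of \ref{localthm}}

\begin{prop}\label{efprop}
Let $\p$ be ordinary and $k(c-1)\ge\dim\CC$. For all but finitely many $s$ with an envelope of type $(\CC,c)$, the ramification index $e$ and the residue degree $f$ of $K_\p(s)/K_\p$ are both less than $kb$.
\end{prop}

\begin{proof}
We work in one chart. Apply Proposition \ref{clusterprop} with $\kappa=kb$. If $e\ge kb$, then $D(s,r)$ contains $k$ pairwise unrelated conjugates of $s$ under inertia. By Proposition \ref{nearprop} with all $a_i=0$, this happens for finitely many $s$.

Now suppose $e<kb\le f$, and let $\sigma$ have degree one. The points $\sigma^as$ with $0\le a<kb$ are distinct, so $k$ of them are pairwise unrelated. Since $|t(s)|\le p^{-1/(kb)}$, we have $|x(\sigma^as)-x(s)^{q^a}|\le p^{-1/(kb)}$ for all $a$. Apply Proposition \ref{nearprop} to each of the finitely many choices of exponents.
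\end{proof}

The basic envelope of an atypical point has $c\ge2$, so we may take $k=\dim G$. The set of atypical points is Galois stable, so one embedding into $\C_p$ accounts for all $v\mid\p$. Theorem \ref{localthm} now follows from Lemmas \ref{typelem} and \ref{ordlem}. \qed

\section{Finiteness in a Residue Disc}\label{discsec}

Points of bounded degree over $K_\p$ lie in finitely many closed subdiscs. We treat each of these with the next lemma, in which $F_y$ is viewed as a flag on $M(\bar s)\otimes\C_p$ by means of \eqref{dwork}.

\begin{lem}\label{disclem}
Let $\Sigma\subsetneq\D$ be Zariski closed and stable under $\exp(\C_pN)$. A closed subdisc contains only finitely many $y$ with $F_y\in\Sigma$.
\end{lem}

\begin{proof}
Otherwise $F_y\in\Sigma$ on the whole subdisc. Locally the period map is $\exp(N\log t)F_y$. It would then take values in $\Sigma$, contradicting its Zariski density.
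\end{proof}

\subsection{Proof of \ref{cmthm}}

Let $W\subset\V_s$ be a CM summand with field $E$. It is not purely of type $(w/2,w/2)$, so it has an $E$-eigenvector $v$ of type $(j,w-j)$ with $j>w/2$. The algebra $\h_s$ commutes with $E$ and so preserves $\C v$. Hence the map $\g_\C\to\HH_s/F^j$ given by $\xi\mapsto\xi v$ kills $\h_{s,\C}+F^0\g_\C$. In the symplectic case it is surjective, and has rank at least $m/2$. In the orthogonal case its image is $v^\perp/F^j$, of dimension greater than $m/2-1$. In both cases $c(s)\ge2$.

Let $p$ lie below an ordinary prime $\p$. By Proposition \ref{efprop}, it suffices to consider the points $s$ in one closed subdisc, say at $\bar s$. Let $M'\subset M(\bar s)$ be the intersection of $\ker N$ with the part of slope greater than $w/2$. It is isotropic. Let $F^+$ denote the largest step of the Hodge filtration with index greater than $w/2$.

If $p$ splits completely in $E$, then $W\otimes\Q_p$ is a sum of lines stable under an open subgroup of the Galois group. By Theorem \ref{compthm} each line is semistable. Its Fontaine module is thus killed by $N$, and has slope equal to its Hodge index. One of these indices exceeds $w/2$. Therefore $M'\cap F^+_s\ne0$, after extending scalars.

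This condition defines a closed subset of $\D$ stable under $\exp(\C_pN)$. It is a proper subset. Indeed, $M'$ lies in a maximal isotropic subspace, and we can place $F^+$ inside a second maximal isotropic subspace meeting the first trivially. Lemma \ref{disclem} now gives finiteness. The last assertion of the theorem holds because infinitely many primes split completely in a given field. \qed

\subsection{Codimension Estimates}

\begin{lem}\label{codimlem}
There are absolute constants $\eta>0$ and $m_0$ with the following property. Suppose $m\ge m_0$ and no Hodge number exceeds $0.7\,m$. Then a split envelope has $c\ge\eta am$. If an exceptional point has no split envelope, its basic envelope has $c\ge\eta m^2$.
\end{lem}

\begin{proof}
We work over $\C$, and write $h_j$ for the Hodge numbers. If a reductive $\h$ contains the grading $\mu$, then $c$ is half the number of non-zero weights of $\mu$ on $\g/\h$.

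Let $W$ be non-degenerate and $\mu$-stable, of dimension $a\le m/2$, and let $\h$ be its stabilizer. Then $\g/\h\cong\mathrm{Hom}(W,W^\perp)$. If $\alpha_j$ and $\beta_j$ are the proportions of $W$ and $W^\perp$ of Hodge index $j$, we get $2c=a(m-a)(1-\sum\alpha_j\beta_j)$. Now
\[ \sum_j\alpha_j\beta_j\le\sum_j\Big(\frac{\alpha_j+\beta_j}2\Big)^2\le\max_j\frac{\alpha_j+\beta_j}2,\qquad 2-\alpha_j-\beta_j\ge\frac{m-h_j}{m-a}. \]
Therefore
\begin{equation}\label{splitbound}
c\ge 0.075\,am ,
\end{equation}
which proves the first claim.

Suppose next that all irreducible $H_s^\circ$-submodules have dimension at most $m/2$. Write $\V_{s,\C}$ as an orthogonal sum of blocks, each either irreducible or of the form $U\oplus U^*$ with $U$ irreducible and isotropic. If no block has dimension above $0.9\,m$, some sum of blocks has dimension between $0.1\,m$ and $0.9\,m$. Then \eqref{splitbound} gives $c(s)\ge0.0075\,m^2$.

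If instead there is a block $U\oplus U^*$ with $\ell=\dim U>0.45\,m$, then $\g/\h_s$ surjects onto $R\oplus R^*$, where $R$ is $\wedge^2U$ or $\mathrm{Sym}^2U$. Let $\ell_i$ be the multiplicity of the weight $i$ in $U$. Then $\ell_i+\ell_{-i}\le0.7\,m$, so
\[ \sum_i\ell_i\ell_{-i}\le\sum_i\Big(\frac{\ell_i+\ell_{-i}}2\Big)^2\le0.35\,m\ell . \]
Counting the non-zero weights of $R$ gives $c(s)\ge(\ell^2-0.35\,m\ell-\ell)/2\gg m^2$.

Finally suppose $H_s^\circ$ acts irreducibly, so that it is semisimple. If it is not simple, it preserves a tensor product of two bilinear spaces of dimension at least two. Its dimension is then at most $m^2/8+O(m)$. If it is simple and different from $G$, the representation is not the standard one of a classical group, and Weyl's dimension formula gives $\dim H_s=O(m)$. A flag variety of $H_s^\circ$ thus has dimension at most $m^2/16+O(m)$. On the other hand,
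\[ \dim\D=\tfrac14\Big(m^2-\sum h_j^2\Big)+O(m)\ge0.075\,m^2-O(m). \]
So $c(s)\ge0.0125\,m^2-O(m)$.
\end{proof}

\subsection{Proof of \ref{critthm}}

Put $k_0=\lceil2/\eta\rceil$ and $\varepsilon=\min(\eta/2,1/m_0)$. The hypothesis on multiplicities forces $\varepsilon m>1$, so $m\ge m_0$ and $\eta m\ge2$. Give each exceptional point its split envelope if it has one, and its basic envelope otherwise. In the first case $\dim\CC\le am$, and in the second $\dim\CC\le m^2$. By Lemma \ref{codimlem}, $k_0(c-1)\ge\dim\CC$ in both.

By Proposition \ref{efprop} and Lemma \ref{typelem}, we may fix the type, a residue degree $f<k_0b$, a point $\bar s\in\Sb(\F_{q^f})$, and a closed subdisc at $\bar s$. By Corollary \ref{flatcor}, the envelopes lie in the variety $\CC'\subset\CC$ of subalgebras stable under $\varphi_f$ and $N$.

The tangent space of $\CC$ at $\h$ is a quotient of $\g/\h$. So the dimension of $\CC'$ at $\h$ is at most the multiplicity of the eigenvalue $1$ of $\varphi_f$ on $\g/\h$. For a split envelope, $\varphi_f$ preserves the two summands, and this multiplicity on $\mathrm{Hom}(W,W^\perp)$ is less than $a\cdot\varepsilon m$. For a basic envelope it is at most the multiplicity on $\mathrm{End}\,M(\bar s)$, which is less than $m\cdot\varepsilon m$. In both cases $\dim\CC'<c$.

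The closure $\Sigma$ of the union of the fibres of $I$ over $\CC'$ is therefore a proper subset of $\D$. It is stable under $\exp(\C_pN)$, and it contains $F_s$ for each of our points. Lemma \ref{disclem} completes the proof. \qed

\section{Application to Pencils of Hypersurfaces}

In this section $w=n$, the degree $\delta$ is large, and implied constants depend only on $n$.

\subsection{General Pencils}

A Lefschetz pencil has large monodromy \cite{Bea}, and $m\sim\delta^{n+1}$. By \cite{Gr}, the $j$-th primitive Hodge number counts the integer points of $[1,\delta-1]^{n+2}$ with coordinate sum $(j+1)\delta$. Its ratio to $m$ thus tends to a value of the density of a sum of $n+2$ independent uniform variables on $[0,1]$. For four variables this density has maximum $2/3$, and further convolution does not increase the maximum. So no Hodge number exceeds $0.7\,m$.

\begin{lem}\label{genlem}
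The Lefschetz pencils with $b>1$ are not Zariski dense among all pencils.
\end{lem}

\begin{proof}
Let $d$ be the dimension of the projective space of hypersurfaces. By Lemma \ref{corrlem}, the pairs $y\ne y'$ which span a Lefschetz pencil and are related on it form a constructible set. For such a pair, $\g_y$ and $\g_{y'}$ are isomorphic as $\Q$-Lie algebras with Hodge structure. So for fixed $y$, the point $y'$ lies in a countable union of fibres of local period maps. By the infinitesimal Torelli theorem \cite{Gr}, these fibres have dimension at most $(n+2)^2-1\le d-2$.

Our set of pairs thus has dimension at most $2d-2$, the dimension of the space of pencils. Each pencil with $b>1$ contributes a curve of pairs, so such pencils are not dense.
\end{proof}

\subsection{A Criterion at One Prime}

Let $\Delta$ be the discriminant of forms of degree $\delta$. It has degree $(n+2)(\delta-1)^{n+1}$. Put $J_0=\lceil4/\varepsilon\rceil$.

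\begin{prop}\label{pencilcrit}
Consider a pencil over $K$ with $b=1$. Suppose its reduction at some odd unramified prime, with residue field $\F_q$, satisfies:
\begin{itemize}
\item[(L)] the restriction of $\Delta$ to the pencil is non-zero and has no multiple root;
\item[(O)] some smooth member over $\overline{\F}_q$ is ordinary;
\item[(P)] for all $f<2k_0$, all $u\in\PP^1(\F_{q^f})$ and all $1\le j\le J_0$,
\[ \big|\#X_u(\F_{q^{fj}})-\#\PP^n(\F_{q^{fj}})\big|\le\tfrac14\,\varepsilon m\,q^{fjn/2}. \]
\end{itemize}
Then the pencil has only finitely many exceptional members.
\end{prop}

\begin{proof}
By (L) the total space is smooth, and each singular member of the reduction has a single ordinary double point \cite[XVII]{SGA7}. Let $\Sb\to\PP^1$ be a double cover branched along $\Delta$, and along a disjoint \'etale divisor of odd degree if $\deg\Delta$ is odd. Pull back the family and blow up the double points. The result is semistable. Each singular fibre is the union of the blow-up $\widetilde X_u$ of the nodal member and a smooth quadric, meeting in a smooth quadric. For this family the prime is ordinary and $b=2$. It remains to check the multiplicities in Theorem \ref{critthm}.

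Let $\bar s\in\Sb(\F_{q^f})$ lie over $u$, with $f<2k_0$. The vanishing cycles are non-zero. So by Picard-Lefschetz theory \cite[XV]{SGA7}, even a nodal $X_u$ has the $\ell$-adic cohomology of $\PP^n$ outside degree $n$, and its $H^n$ injects into that of a smooth member. By Deligne's bounds \cite{Weil2} we can write
\[ \#X_u(\F_{q^{fj}})-\#\PP^n(\F_{q^{fj}})=(-1)^nq^{fjn/2}\sum_i\alpha_i^j , \]
with at most $m$ numbers $\alpha_i$, all in the closed unit disc. The Fej\'er kernel
\[ 1+2\sum_{j=1}^{J_0}\Big(1-\frac j{J_0+1}\Big)\mathrm{Re}(z^j) \]
is non-negative on that disc and equals $J_0+1$ at $z=1$. Suppose $\omega$, with $|\omega|=1$, occurs $\nu$ times among the $\alpha_i$. Summing the kernel over the points $\alpha_i/\omega$ and using (P) gives $\nu(J_0+1)\le m+J_0\varepsilon m/4$. Thus $\nu\le\varepsilon m/2$.

If $X_u$ is smooth, the $q^{fn/2}\alpha_i$ are the eigenvalues of $\varphi_f$ \cite{KM}. If it is nodal, the weight spectral sequence \cite{Mok} shows that all but $O(1)$ eigenvalues of $\varphi_f$ come from $H^n_{\mathrm{cris}}(\widetilde X_u)$. The point counts of $\widetilde X_u$ and $X_u$ differ by those of a quadric and a point. So by \cite{KM}, all but $O(1)$ of these eigenvalues are among the $q^{fn/2}\alpha_i$ with $|\alpha_i|=1$. In either case every multiplicity is at most $\varepsilon m/2+O(1)<\varepsilon m$.
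\end{proof}

\begin{rem}
The trivial bound on point counts shows that (P) is automatic when $q$ is below a small power of $\delta$.
\end{rem}

\subsection{Proof of \ref{pencilthm}}

Let $p>n+1$ be prime, and choose $(P_0,P_1)$ uniformly at random over $\F_p$. We estimate the probability that each condition fails.

\medskip\noindent\emph{Condition (L).} The form $\Delta$ is geometrically irreducible modulo $p$ \cite{Dem}, so a general line meets it transversally. Thus (L) is the non-vanishing of a non-zero polynomial of degree $\delta^{O(1)}$ in the coefficients. By the Schwartz-Zippel lemma it fails with probability at most $\delta^{O(1)}/p$.

\medskip\noindent\emph{Condition (O).} The general hypersurface is ordinary \cite{Il1}. So the smooth non-ordinary ones form a divisor. It is cut out by the Hasse invariants, which are the determinants of the maps from the steps of the conjugate filtration to the quotients $\HH/F^j$.

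To bound its degree, take a general pencil over $\overline{\F}_p$, lift it to the Witt vectors, and form the semistable family used above. By \cite{Il2}, its logarithmic Hodge sheaves are locally free, and the Hodge and conjugate spectral sequences degenerate. The $j$-th Hasse invariant is then a section of $(\det\HH/F^j)^{\otimes(1-p)}$ on the complete curve, and has $(p-1)\deg F^j$ zeros. The degree of $F^j$ may be computed in characteristic zero, where it is $O(m\deg\Delta)$ by the Arakelov inequality \cite{JZ}. The divisor thus has degree at most $\delta^{O(1)}p$.

Fix $u\in\F_{p^2}\setminus\F_p$. Then $P_0+uP_1$ is uniformly distributed among the forms over $\F_{p^2}$. By the Schwartz-Zippel lemma over $\F_{p^2}$, it is singular or non-ordinary with probability at most $\delta^{O(1)}/p$.

\medskip\noindent\emph{Condition (P).} Fix $f,u,j$ and put $e=fj=O(1)$. For a closed point $z\in\PP^{n+1}_{\F_p}$ of degree dividing $e$, let $\xi_z\in[0,e]$ be the number of geometric points over $z$ which lie on $X_u$. Then $\#X_u(\F_{p^e})=\sum_z\xi_z$. A geometric point of degree $a$ lies on $X_u$ with probability at most $p^{-a}$, with equality if $a=e$. So the mean of the sum is $\#\PP^n(\F_{p^e})+O(p^{en/2})$.

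Forms of degree $\delta$ restrict surjectively to any finite subscheme of length at most $\delta$. Hence the $\xi_z$ are $\tau$-wise independent, where $\tau$ is the largest even integer not exceeding $\delta/e$. For even $\tau\ge4$, a sum of $\tau$-wise independent variables in $[0,1]$ with mean $\bar\xi$ deviates from $\bar\xi$ by at least $R$ with probability at most
\[ 8\big((\tau\bar\xi+\tau^2)/R^2\big)^{\tau/2} \]
by \cite[Lem.~2.3]{BR}. Apply this to the $\xi_z/e$ with $R=\varepsilon m\,p^{en/2}/(8e)$. The base of the power is $O(\delta^2/m^2)$, which is below $1/4$. There are $O(p^{2k_0})$ triples $(f,u,j)$. So (P) fails with probability $O(p^{2k_0}\exp(-\gamma_1\delta))$, for some $\gamma_1>0$.

\medskip\noindent\emph{Conclusion.} Put $\gamma=\gamma_1/(8k_0)$. Consider the unramified primes of $K$ of degree one with norm between $\exp(\gamma\delta)$ and $\exp(2\gamma\delta)$. For large $\delta$ there are at least $\exp(\gamma\delta)$ of them, by the prime ideal theorem. At each of them, the probability that one of the three conditions fails is at most $\exp(-1)$. By the Chinese remainder theorem, the pairs which fail at all these primes have density at most $\exp(-\exp(\gamma\delta))$. The pairs excluded by Lemma \ref{genlem} have density zero. Proposition \ref{pencilcrit} applies to all the others. \qed

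\begin{thebibliography}{BKU2}
\small
\bibitem[BBU]{BBU} G.~Baldi, G.~Binyamini, D.~Urbanik, \emph{Algebraic Hodge generic points are dense}, arXiv:2606.08882.
\bibitem[BKU1]{BKU1} G.~Baldi, B.~Klingler, E.~Ullmo, \emph{On the distribution of the Hodge locus}, Invent. Math. 235 (2024).
\bibitem[BKU2]{BKU2} G.~Baldi, B.~Klingler, E.~Ullmo, \emph{Non-density of the exceptional components of the Noether-Lefschetz locus}, arXiv:2312.11246.
\bibitem[Bea]{Bea} A.~Beauville, \emph{Le groupe de monodromie des familles universelles d'hypersurfaces et d'intersections compl\`etes}, Lecture Notes in Math. 1194 (1986).
\bibitem[BR]{BR} M.~Bellare, J.~Rompel, \emph{Randomness-efficient oblivious sampling}, Proc. 35th FOCS (1994).
\bibitem[BO]{BO} P.~Berthelot, A.~Ogus, \emph{$F$-isocrystals and de Rham cohomology I}, Invent. Math. 72 (1983).
\bibitem[BCFN]{BCFN} D.~Bl\'azquez-Sanz, G.~Casale, J.~Freitag, J.~Nagloo, \emph{A differential approach to Ax-Schanuel, I}, arXiv:2102.03384.
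\bibitem[Bui]{Bui} A.~Buium, \emph{Geometry of $p$-jets}, Duke Math. J. 82 (1996).
\bibitem[CT]{CT} A.~Cadoret, A.~Tamagawa, \emph{A uniform open image theorem for $\ell$-adic representations II}, Duke Math. J. 162 (2013).
\bibitem[\v{C}K]{CK} K.~\v{C}esnavi\v{c}ius, T.~Koshikawa, \emph{The $A_{\mathrm{inf}}$-cohomology in the semistable case}, Compos. Math. 155 (2019).
\bibitem[Col]{Col} R.~Coleman, \emph{Ramified torsion points on curves}, Duke Math. J. 54 (1987).
\bibitem[DO]{DO} C.~Daw, M.~Orr, \emph{The large Galois orbits conjecture under multiplicative degeneration}, preprint (2023).
\bibitem[De1]{Weil2} P.~Deligne, \emph{La conjecture de Weil II}, Publ. Math. IH\'ES 52 (1980).
\bibitem[De2]{DeOrd} P.~Deligne, with L.~Illusie, \emph{Cristaux ordinaires et coordonn\'ees canoniques}, Lecture Notes in Math. 868 (1981).
\bibitem[Dem]{Dem} M.~Demazure, \emph{R\'esultant, discriminant}, Enseign. Math. 58 (2012).
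\bibitem[DP]{DP} N.~Dogra, S.~Pandit, \emph{A Buium-Coleman bound for the Zilber-Pink conjecture for curves inside abelian varieties}, arXiv:2608.24474.
\bibitem[DS]{DS} N.~Dogra, A.~Saha, \emph{Arithmetic jet spaces and the unramified Zilber-Pink conjecture for subvarieties of abelian varieties}, arXiv:2610.17325.
\bibitem[DV]{DV} V.~Drinfeld, S.~Vl\u{a}du\c{t}, \emph{Number of points of an algebraic curve}, Funct. Anal. Appl. 17 (1983).
\bibitem[Gr]{Gr} P.~Griffiths, \emph{On the periods of certain rational integrals I}, Ann. of Math. 90 (1969).
\bibitem[HK]{HK} O.~Hyodo, K.~Kato, \emph{Semi-stable reduction and crystalline cohomology with logarithmic poles}, Ast\'erisque 223 (1994).
\bibitem[Il1]{Il1} L.~Illusie, \emph{Ordinarit\'e des intersections compl\`etes g\'en\'erales}, The Grothendieck Festschrift II (1990).
\bibitem[Il2]{Il2} L.~Illusie, \emph{R\'eduction semi-stable et d\'ecomposition de complexes de de Rham \`a coefficients}, Duke Math. J. 60 (1990).
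\bibitem[JZ]{JZ} J.~Jost, K.~Zuo, \emph{Arakelov type inequalities for Hodge bundles over algebraic varieties I}, J. Algebraic Geom. 11 (2002).
\bibitem[KM]{KM} N.~Katz, W.~Messing, \emph{Some consequences of the Riemann hypothesis for varieties over finite fields}, Invent. Math. 23 (1974).
\bibitem[KKMS]{KKMS} G.~Kempf, F.~Knudsen, D.~Mumford, B.~Saint-Donat, \emph{Toroidal Embeddings I}, Lecture Notes in Math. 339 (1973).
\bibitem[LV]{LV} B.~Lawrence, A.~Venkatesh, \emph{Diophantine problems and $p$-adic period mappings}, Invent. Math. 221 (2020).
\bibitem[MP]{MP} D.~Maulik, B.~Poonen, \emph{N\'eron-Severi groups under specialization}, Duke Math. J. 161 (2012).
\bibitem[Mok]{Mok} A.~Mokrane, \emph{La suite spectrale des poids en cohomologie de Hyodo-Kato}, Duke Math. J. 72 (1993).
\bibitem[OAI]{OAI} OpenAI, \emph{The $E\times\mathrm{CM}$ component of Zilber-Pink for curves in $\mathcal{A}_2$} and \emph{Elliptic squares and Zilber-Pink for curves in $\mathcal{A}_2$}, preprints (2026), github.com/openai/math.
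\bibitem[Pap]{Pap} G.~Papas, \emph{The Zilber-Pink conjecture for curves in $Y(1)^3$}, arXiv:2611.39180.
\bibitem[Ric]{Ric} R.~Richardson, \emph{A rigidity theorem for subalgebras of Lie and associative algebras}, Illinois J. Math. 11 (1967).
\bibitem[SGA7]{SGA7} P.~Deligne, N.~Katz, \emph{Groupes de monodromie en g\'eom\'etrie alg\'ebrique II}, Lecture Notes in Math. 340 (1973).
\bibitem[Tsj]{Tsuji} T.~Tsuji, \emph{$p$-adic \'etale cohomology and crystalline cohomology in the semi-stable reduction case}, Invent. Math. 137 (1999).
\bibitem[Tsz]{Tsz} N.~Tsuzuki, \emph{Minimal slope conjecture of $F$-isocrystals}, Invent. Math. 231 (2023); arXiv:1910.03871.
\bibitem[Urb]{U} D.~Urbanik, \emph{Geometric $G$-functions and atypicality}, arXiv:2301.01857.
\end{thebibliography}

\end{document}
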